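\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\scrD}{\mathscr{D}}
\newcommand{\del}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\Aff}{Aff}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The isometry type of the space of metric structures on a hyperbolic group}
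\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spaces of metric structures $\scrD(G)$ of all non-elementary torsion-free hyperbolic groups are isometric to each other, and that groups with torsion produce at most one further isometry type. For every non-elementary hyperbolic group, $\scrD(G)$ is homeomorphic to the linear span of the Hilbert cube, and its completion is a homogeneous metric space that does not depend on $G$ and contains all separable metric spaces. As a step in the proof we construct globally stable cylinders on all these groups, answering a question of Rips and Sela.
\end{abstract}

\maketitle

\noindent\textbf{Mathematics Subject Classification (2020).} 20F67, 20F65, 37B10, 51F30.

\section{Introduction}

Let $G$ be a non-elementary hyperbolic group. Each geometric action of $G$ on a geodesic space gives a left-invariant hyperbolic pseudometric on $G$ that is quasi-isometric to a word metric. We write $\calD(G)$ for the set of all pseudometrics with these properties. Furman \cite{Furman} considered them up to scaling and bounded error, and Oreg\'on-Reyes \cite{OR} began the study of the resulting deformation space as a metric space.

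\begin{defi}
The \emph{space of metric structures} $\scrD(G)$ is the quotient of $\calD(G)$ in which $d_1$ and $d_2$ are identified when $d_1-kd_2$ is bounded for some $k>0$. Its metric is
$$\Delta([d_1],[d_2])=\log\inf\{\lambda_1\lambda_2 \colon \lambda_1^{-1}d_2-C\leq d_1\leq \lambda_2d_2+C \text{ for some } C\}.$$
\end{defi}

For a surface group this space contains Teichm\"uller space, and for a free group it contains outer space, both with their symmetrized Thurston metrics.

Oreg\'on-Reyes showed that $\scrD(G)$ is contractible and unbounded \cite[Thm.~1.3]{OR}. Cantrell and Reyes \cite{CR} then proved that any two points lie on a bi-infinite geodesic, their Manhattan geodesic. For torsion-free $G$, Cantrell, Mart\'inez-Granado and Reyes \cite{CMR} identified the completion of $\scrD(G)$ with a space of reparameterizations of the geodesic flow. Cantrell, Carrasco, Corso and Rodr\'iguez Hertz \cite{CCCR} embedded $\scrD(G)$ isometrically into a space of quasimorphisms on a subshift of finite type. The flow and the subshift in these descriptions depend on $G$. Our purpose is to show that the space itself hardly does.

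\subsection{The isometry type}
Let $\Rad(G)$ be the maximal finite normal subgroup of $G$. We say that $G$ has \emph{type I} if $G/\Rad(G)$ has no element of order two, and \emph{type II} otherwise.

\begin{thm}\label{main}
Let $G$ be a non-elementary hyperbolic group. Then $\scrD(G)$ is isometric to $\scrD(F_2)$ if $G$ has type I, and to $\scrD(\Z/2*\Z/2*\Z/2)$ if $G$ has type II. In particular, all non-elementary torsion-free hyperbolic groups have isometric spaces of metric structures.
\end{thm}

The isometries are surjective and are induced by linear maps, so they also match the Manhattan geodesics. We have not been able to decide whether the two model spaces are isometric to each other. By Theorem \ref{topology} below, neither their topology nor their completions distinguish them.

For $k\geq 3$ the isometry group of outer space is exactly $\Out(F_k)$ \cite{FM}. Since this group acts faithfully on $\scrD(F_k)$, Theorem \ref{main} shows that such rigidity fails badly for metric structures, even when $\Out(G)$ is trivial.

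\begin{coro}
If $G$ has type I, then the isometry group of $\scrD(G)$ contains $\Out(F_k)$ for all $k\geq 3$. Moreover, $\scrD(G)$ contains isometric copies of all outer spaces and of the Teichm\"uller spaces of all closed hyperbolic surfaces.
\end{coro}

The proof of Theorem \ref{main} has a geometric half and a combinatorial half. The space $\scrD(G)$ is determined by an ordered vector space $V(G)$ of almost additive functions. We first code the elements of $G$ by the words of a regular language, in such a way that cutting a geodesic changes only boundedly many letters. This identifies $V(G)$ with the analogous space for the language. We then compare any two such languages by bijections that almost commute with cutting. These bijections are in the spirit of the wobbling maps of Hartnick and Schweitzer \cite{HS} and of Whyte's bounded-displacement bijections \cite{Whyte}.

\subsection{The topology and the completion}
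Let $\Sigma$ be the linear span in $\ell^2$ of the Hilbert cube $\prod_n[-2^{-n},2^{-n}]$. The next result strengthens both contractibility and unboundedness, for groups of either type.

\begin{thm}\label{topology}
Let $G$ be a non-elementary hyperbolic group.
\begin{itemize}
\item[i)] $\scrD(G)$ is homeomorphic to $\Sigma$.
\item[ii)] The completion of $\scrD(G)$ is isometric to the space of rays of strictly positive continuous affine functions on the Poulsen simplex, with Hilbert's projective metric. Its isometry group is transitive, and it contains an isometric copy of every separable metric space.
\end{itemize}
\end{thm}

\subsection{Stable cylinders}
Our coding rests on the following result, stated for a word metric.

\begin{thm}\label{cylinders}
For every non-elementary hyperbolic group $G$ there are constants $\theta,N$ and sets $C(x,y)\subset G$ such that, for all $g,x,y,y'\in G$:
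\begin{itemize}
\item[i)] $C(gx,gy)=gC(x,y)$ and $C(y,x)=C(x,y)$;
\item[ii)] $C(x,y)$ contains each geodesic $[x,y]$ and lies in its $\theta$-neighborhood;
\item[iii)] in the ball of radius $(y|y')_x$ about $x$, the sets $C(x,y)$ and $C(x,y')$ differ in at most $N$ points.
\end{itemize}
\end{thm}

Such sets are \emph{globally stable cylinders}. Rips and Sela \cite{RS} constructed them for $C'(1/8)$ groups and asked whether all torsion-free hyperbolic groups have them. Lazarovich and Sageev \cite{LS} treated cubulated groups, and Petyt, Spriano and Zalloum \cite{PSZ} treated residually finite ones. We need no finite quotients, which is relevant since a hyperbolic group that is not residually finite has been announced in \cite{OA}. Our construction uses paths that may jump from one geodesic to another at a sparse set of places. It is related to the coarse piecewise geodesics of \cite{RS} and to the modification of projections in \cite{BBFS}.

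\medskip
\paragraph{\textbf{Organization of the paper.}} Section \ref{secprelim} introduces the spaces of potentials on groups and on languages. Theorem \ref{cylinders} is proved in Section \ref{seccyl}. Theorem \ref{main} is split into Proposition \ref{coding}, proved in Section \ref{seccode}, and Propositions \ref{freeletter} and \ref{constraints}, proved in Section \ref{seclang}. Section \ref{sectop} contains the proof of Theorem \ref{topology}.

\medskip
\paragraph{\textbf{Convention.}} A quantity is called \emph{bounded} if it has a bound depending only on the groups, languages, functions and constants fixed so far. The bound never depends on the variable group elements or words.

\section{Preliminaries}\label{secprelim}

\subsection{Hyperbolic groups}
Our reference is \cite{BH}. Fix a word metric $d$ on $G$, write $|g|=d(1,g)$, and denote Gromov products by $(x|y)_z$. Geodesics are sequences of vertices. Choose an integer $\del\geq1$ so that
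$$(x|z)_p\geq\min((x|y)_p,(y|z)_p)-\del,\qquad (x|y)_p\leq d(p,[x,y])\leq (x|y)_p+\del,$$
and so that points of $[p,x]$ and $[p,y]$ at the same distance $\leq (x|y)_p$ from $p$ are $\del$-close. We use three standard facts.

\begin{itemize}
\item[(H1)] There is $D_0$ such that for each $D'$ there are $c,D_1$ with the following property. If $g$ moves $p$ and $q$ by at most $D'$, then it moves all points of $[p,q]$ by at most $D_1$. If moreover $g$ has finite order, it moves those at distance $\geq c$ from both ends by at most $D_0$. (For the last claim, use a thin triangle on $p$, $q$ and a quasi-center of an orbit of $g$.)

\item[(H2)] Fix $D_1$. For a maximal infinite virtually cyclic subgroup $Z$, let $A_Z$ be the set of points moved by at most $D_1$ by some infinite order element of $Z$. The non-empty sets $A_Z$ are called \emph{axes}. They fall into finitely many $G$-orbits, and $A_Z$ is a finite union of $Z$-orbits. Hence there are constants $a,\ell$ such that every axis is within Hausdorff distance $a$ of a bi-infinite geodesic, and the $\del$-neighborhoods of distinct axes meet in diameter less than $\ell$.

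\item[(H3)] There are a finite symmetric set $U$ and a constant $\rho_0$ such that any $g,h$ are \emph{joined} by some $u\in U$, meaning that $|guh|\geq|g|+|h|-\rho_0$ \cite{AL}. If $g_1,\dots,g_n$ are long enough and $u_i$ joins $g_i$ to $g_{i+1}$, then by the local-to-global principle the path spelling $g_1u_1g_2\cdots g_n$ is a quasigeodesic, with constants depending only on $G$.
\end{itemize}

\subsection{Potentials and metric structures}
A \emph{potential} on $G$ is a function $f:G\to\R$ such that, for each $\rho$, the quantity $f(gh)-f(g)-f(h)$ is bounded on the pairs with $|gh|\geq|g|+|h|-\rho$. Compare the hyperbolic metric potentials of \cite{CRS}. By the Morse lemma the notion does not depend on the word metric. A potential changes by a bounded amount when its argument is multiplied on either side by a bounded element.

Let $V(G)$ be the space of potentials modulo bounded functions. It is ordered by the cone of potentials that are bounded below, and it has the involution $\bar f(g)=f(g^{-1})$. An \emph{isomorphism} of such spaces is a linear bijection that matches the cones and the involutions. Clearly $V(G)\cong V(G/\Rad(G))$. An \emph{order unit} is an element whose positive multiples dominate every element. Since potentials grow at most linearly, $f$ is an order unit if and only if $f(g)\geq k|g|-C$ for some $k>0$ and $C$.

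The following is essentially known, see \cite{CR,CMR}.

\begin{lemma}\label{cone}
The map $d'\mapsto d'(1,\cdot)$ identifies $\scrD(G)$ with the set of rays of order units of $V(G)$ fixed by the involution. An isomorphism $V(G)\to V(H)$ induces a surjective isometry $\scrD(G)\to\scrD(H)$.
\end{lemma}
\begin{proof}
For $d'\in\calD(G)$, Gromov products for $d'$ are bounded in terms of those for $d$ \cite[Prop.~2.3 and Lem.~2.5]{OR}. So $d'(1,\cdot)$ is a symmetric potential, and it is an order unit.

Conversely, let $f$ be a symmetric potential that is an order unit. Approximate four points of $G$ by a tree, and give each edge the length $\max(0,f(x^{-1}y))$, where $x,y\in G$ approximate its ends. As $f$ is bounded below, the function $f(x^{-1}y)$ agrees on the four points with this tree pseudometric up to bounded error. So it satisfies the triangle and four-point inequalities up to bounded error. Adding a large constant off the diagonal, and setting it to zero on the diagonal, we get an element of $\calD(G)$.

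The last claim holds because $\Delta$ is defined in terms of the order alone.
\end{proof}

\subsection{Languages}
An \emph{alphabet} is a finite set $A$ with an involution $a\mapsto\bar a$, which may have fixed letters. We put $\ov{a_1\cdots a_n}=\bar a_n\cdots\bar a_1$, and call $w$ a \emph{palindrome} if $\bar w=w$. Subwords are always made of consecutive letters. The set of \emph{reduced} words, those with no subword $a\bar a$, is $\Red(A)$. By a \emph{language} we mean a non-empty subset $L\subset\Red(A)$ closed under subwords and under the involution. A set of words is \emph{regular} if a finite automaton recognizes it. A regular language has only finitely many follower sets $\Fol(u)=\{v\colon uv\in L\}$.

A \emph{potential} on $L$ is a function $F$ for which $|F(uv)-F(u)-F(v)|$ is bounded over $uv\in L$, the supremum being its \emph{defect}. These are called quasimorphisms in \cite{CCCR}. We define $V(L)$, with its cone and involution, as for groups.

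Write $u\approx v$ if $v$ is obtained from $u$ by boundedly many insertions and deletions of letters. If $u_i,v_j\in L$ and $k,l$ are bounded, then cutting into common pieces gives
\begin{equation}\label{edit}
u_1\cdots u_k\approx v_1\cdots v_l\quad\Longrightarrow\quad \sum F(u_i)-\sum F(v_j)\ \text{ is bounded}.
\end{equation}
A map $\Phi$ between languages is \emph{stable} if it commutes with the involution and $\Phi(uv)\approx\Phi(u)\Phi(v)$. The next lemma is immediate from \eqref{edit}.

\begin{lemma}\label{stable}
\begin{itemize}
\item[i)] A stable bijection $L\to L'$ with stable inverse induces $V(L)\cong V(L')$.
\item[ii)] If $L\subset L'$ and each word of $L'$ is a product of boundedly many letters and words of $L$, then restriction gives $V(L')\cong V(L)$.
\end{itemize}
\end{lemma}

\begin{defi}
A language $L$ is \emph{admissible} if it is regular, grows exponentially, and is irreducible: for $u,v\in L$ there is $p$ with $upv\in L$. It has \emph{type I} if its alphabet has no fixed letter, and \emph{type II} if each of its words is a subword of a palindrome in $L$.
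\end{defi}

By regularity the connecting word $p$ can be taken of bounded length. A word $m\in L$ is \emph{synchronizing} if $um,mv\in L$ implies $umv\in L$. Any word $m_0\in L$ whose follower set is minimal under inclusion is synchronizing, and so is any word of $L$ containing it. Hence every word $w$ of an admissible language can be \emph{closed up}: there are $p,p'$ of bounded length such that $\alpha=m_0pwp'$ satisfies $\alpha m_0\in L$, and then all powers of $\alpha$ are in $L$.

\section{Globally stable cylinders}\label{seccyl}
In this section we prove Theorem \ref{cylinders}. Put
$$r=10\del,\qquad R=r+D_0+2\del,\qquad D=20R.$$
Take $c,D_1$ from (H1) with $D'=2D$, and then the axes and $a,\ell$ from (H2). All of these constants may be taken to be positive integers.

A pair $(p,q)$ is \emph{rigid} if $d(p,q)\geq 2D$, and every $g\in G$ that moves both $p$ and $q$ by at most $2D$ moves both by at most $D_0$.

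\begin{lemma}\label{dichotomy}
There is $\kappa$ with the following property. If a geodesic segment of length at least $2\kappa$ contains no rigid pair with $d(p,q)\leq2\kappa$, then its points at distance at least $\kappa$ from the ends lie in a single axis.
\end{lemma}
\begin{proof}
Let $n$ be the cardinality of a ball of radius $D_0$, and $\kappa=\ell+D+(n+1)c$. Let $z$ be at distance at least $\kappa$ from the ends. For $1\leq j\leq n+1$ let $p_j,q_j$ be the two points of the segment at distance $\ell+D+jc$ from $z$. Some $g_j$ moves both by at most $2D$, and one of them by more than $D_0$.

Suppose all $g_j$ have finite order. By (H1), $g_j$ moves $z$, and $p_i,q_i$ for $i<j$, by at most $D_0$. So the $g_j$ are $n+1$ distinct elements sending $z$ into a set of cardinality $n$, which is absurd. Thus some $g_j$ has infinite order, and the subsegment of radius $\ell$ about $z$ lies in an axis. By (H2), adjacent points $z$ give the same axis.
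\end{proof}

A \emph{marker} is a rigid pair $(p,q)$ with $d(p,q)\leq 2\kappa$, and its \emph{color} is $b=p^{-1}q$. There are finitely many colors. Let $Q(p,q)$ be the set of $q'\in G$ such that some geodesic starting at $p$ passes within $r$ of $q'b^{-1}$ and afterwards within $r$ of $q'$. In the next two proofs $\|z\|=d(p,z)$, and Gromov products without a subscript are based at $p$.

\begin{lemma}\label{sparse}
If $q',q''\in Q(p,q)$ and $d(q',q'')\leq D$, then $d(q',q'')\leq D_0$.
\end{lemma}
\begin{proof}
Let $p'=q'b^{-1}$, and let $u',v'$ be points within $r$ of $p',q'$, in this order on a geodesic from $p$. Define $p'',u'',v''$ likewise. Both $\|v'\|-\|u'\|$ and $\|v''\|-\|u''\|$ are within $2r$ of $|b|\geq 2D$, and $d(v',v'')\leq D+2r$. Hence
$$(v'|v'')\geq\|v'\|-D-2r\geq\|u'\|,\qquad \bigl|\|u'\|-\|u''\|\bigr|\leq D+6r.$$
Thinness gives $d(p',p'')\leq D+8r+\del\leq2D$. The element $q''q'^{-1}$ sends the rigid pair $(p',q')$ to $(p'',q'')$, and the claim follows.
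\end{proof}

We now define a half-space for each marker, by allowing geodesics to jump near $Q(p,q)$.

\begin{defi}
A \emph{chain} from $(p,q)$ to $y$ consists of points $q_0=q$ and $q_1,\dots,q_k\in Q(p,q)$, with $k\geq0$, and geodesics $\sigma_0,\dots,\sigma_k$ starting at $p$, such that:
\begin{itemize}
\item $\sigma_0$ contains $q$, $\sigma_k$ ends at $y$, and each $\sigma_i$ passes within $R$ of $q_i$;
\item for $i<k$, $\sigma_i$ afterwards passes within $R$ of $q_{i+1}$, and $d(q_i,q_{i+1})\geq8R$.
\end{itemize}
The set of $y$ for which a chain exists is $H(p,q)$.
\end{defi}

Part ii) of the next lemma says that membership in $H(p,q)$ is settled as soon as one passes another marker of the same color.

\begin{lemma}\label{screen}
Let $y\in H(p,q)$.
\begin{itemize}
\item[i)] $(p|y)_q\leq\del$, and the points $q_i$ of any chain to $y$ are within $R+2\del$ of $[p,y]$.
\item[ii)] Let $q'\in Q(p,q)$ satisfy $d(p,q')\geq d(p,q)+8R$. If geodesics $[p,y]$ and $[p,y']$ both pass within $r$ of $q'$, then $y'\in H(p,q)$.
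\end{itemize}
\end{lemma}
\begin{proof}
Take a chain to $y$ and let $z_i$ be the end of $\sigma_i$. The definition gives
$$\|q_{i+1}\|\geq\|q_i\|+4R,\qquad (q_i|z_i)\geq\|q_i\|-R,\qquad (z_{i-1}|z_i)\geq\|q_i\|-2R.$$
By downward induction, starting from $z_k=y$, the four-point inequality yields
\begin{equation}\label{chain}
(z_{i-1}|y)\geq\|q_i\|-2R-\del,\qquad\text{and hence}\qquad (q_i|y)\geq\|q_i\|-R-\del.
\end{equation}
Since $(q|z_0)=\|q\|$, we get in the same way $(q|y)\geq\|q\|-\del$. This proves i).

For ii), note that $(q'|y)\geq\|q'\|-r$. Suppose first that $\bigl|\|q_i\|-\|q'\|\bigr|<8R$ for some $i\geq1$. By \eqref{chain} we have $(q_i|q')\geq\min(\|q_i\|,\|q'\|)-R-2\del$, so $d(q_i,q')\leq 10R+4\del\leq D$. By Lemma \ref{sparse}, $d(q_i,q')\leq D_0$. Thus $[p,y']$ passes within $R$ of $q_i$, and $\sigma_0,\dots,\sigma_{i-1},[p,y']$ is a chain to $y'$.

Otherwise, let $i\geq0$ be the last index with $\|q_i\|\leq\|q'\|-8R$. Either $z_i=y$, or $\|q_{i+1}\|\geq\|q'\|+8R$ and then $(z_i|y)\geq\|q'\|$. In both cases $(q'|z_i)\geq\|q'\|-r-\del$. So $\sigma_i$ passes within $r+2\del\leq R$ of $q'$, necessarily after passing $q_i$. Then $q_0,\dots,q_i,q'$ and $\sigma_0,\dots,\sigma_i,[p,y']$ form a chain to $y'$.
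\end{proof}

A marker $(p,q)$ is \emph{active} for $(x,y)$ if $y\in H(p,q)$ and $x\in H(q,p)$. Taking $k=0$, we see that a marker lying in the order $p,q$ on a geodesic $[x,y]$ is active. Conversely, an active marker has $(p|y)_q\leq\del$ and $(x|q)_p\leq\del$. Since $d(p,q)\geq2D$, the four-point inequality gives $(x|y)_p,(x|y)_q\leq2\del$. So $p$ and $q$ are within $3\del$ of every geodesic $[x,y]$, and $d(x,q)\geq d(x,p)+d(p,q)-2\del$.

\begin{lemma}\label{few}
Only boundedly many markers $(p,q)$ with $d(x,q)\leq(y|y')_x-3\del$ are active for $(x,y)$ and not for $(x,y')$.
\end{lemma}
\begin{proof}
Such a marker has $y\in H(p,q)$ and $y'\notin H(p,q)$. Suppose that $(p,q)$ and $(p',q')$ are two of them, of the same color, with $d(x,q')\geq d(x,q)+10R$. The points $p,p',q'$ lie within $4\del$ of both $[x,y]$ and $[x,y']$, in this order. So $[p,y]$ and $[p,y']$ pass within $9\del\leq r$ of $p'$ and then of $q'$. In particular $q'\in Q(p,q)$. Also $d(p,q')\geq d(x,q')-d(x,p)\geq d(p,q)+8R$. This contradicts Lemma \ref{screen} ii). Hence for each color the points $q$ lie in a set of bounded diameter.
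\end{proof}

\begin{proof}[Proof of Theorem \ref{cylinders}]
Let $P(x,y)$ consist of $x$, $y$ and the points of all markers active for $(x,y)$. Call $z$ \emph{axial} for $(x,y)$ if there are an axis $A\ni z$ and a geodesic $[x,y]$ having a subsegment of length $\ell$ that lies in $A$ and passes within $4a+1$ of $z$. Put $M=10(\kappa+\ell+4a+1+\del)$, and define $C(x,y)$ as the union of the $M$-neighborhood of $P(x,y)$ and the set of axial points.

Property i) and the existence of $\theta$ are clear. A point of $[x,y]$ at distance more than $M$ from $P(x,y)$ is axial by Lemma \ref{dichotomy}, which gives ii).

For iii), it suffices by symmetry and ii) to count the points $z\in C(x,y)\setminus C(x,y')$ with $d(x,z)\leq(y|y')_x-2M$. By Lemma \ref{few}, only boundedly many of them are within $M$ of $P(x,y)$. We finish by showing that none is axial for $(x,y)$.

Suppose $z$ is axial, with axis $A$ and subsegment $\sigma$. Then $\sigma$ is $\del$-close to $[x,y']$, so some $w\in[x,y']$ is within $4a+1+\del$ of $z$. As $d(z,P(x,y'))>M$, Lemma \ref{dichotomy} shows that the subsegment $\sigma'\subset[x,y']$ of radius $M/2-\kappa$ about $w$ lies in an axis. The $\del$-neighborhood of that axis contains $\sigma$, so it equals $A$. Project $A$ to a geodesic line, moving points by at most $a$. The image of $\sigma'$ has steps of size at most $2a+1$, and its ends are on opposite sides of the image of $z$. So $\sigma'$ passes within $4a+1$ of $z$. Thus $z$ is axial for $(x,y')$, a contradiction.
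\end{proof}

\section{Coding by a regular language}\label{seccode}
The aim of this section is the following proposition.

\begin{prop}\label{coding}
For every non-elementary hyperbolic group $G$ there is an admissible language $L$, of the same type as $G$, such that $V(G)\cong V(L)$.
\end{prop}

We may assume that $\Rad(G)$ is trivial, and we do so throughout the section.

\subsection{Slices}
We slice the cylinders as in \cite{RS}. For $z,z'\in C(x,y)$, write $z\prec z'$ if $d(z,z')>10\theta$ and $d(x,z)<d(x,z')$. For points this far apart, $\prec$ is the order of their nearest point projections to $[x,y]$, so it is reversed when $x$ and $y$ are exchanged. Let
$$\eta(z)=\#\{z'\colon z'\prec z\}-\#\{z'\colon z\prec z'\}.$$
The \emph{slices} are the non-empty level sets of $\eta$. Listed by increasing $\eta$, they form a sequence $\gamma(x,y)=(v_0,\dots,v_n)$. It is equivariant, and $\gamma(y,x)$ is its reverse.

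If $z'$ projects more than $12\theta$ beyond $z$, then $\eta(z)<\eta(z')$. As $C(x,y)$ contains $[x,y]$, it follows that the slices have bounded diameter and form a uniform quasigeodesic, which follows $[x,y]$ monotonically up to bounded error.

For nearby $z,z'$, the number $\eta(z)-\eta(z')$ depends only on $x$ and on the part of the cylinder at bounded distance from $z$. So by Theorem \ref{cylinders} iii), the parts of $\gamma(x,y)$ and $\gamma(x,y')$ within $(y|y')_x$ of $x$ agree after boundedly many slices are deleted. Applying this from each end, we obtain for every fixed $\rho$
\begin{equation}\label{subpath}
\begin{gathered}
d(x,z)+d(z,z')+d(z',y)\leq d(x,y)+\rho\\
\Longrightarrow\quad \gamma(z,z')\approx\text{the part of $\gamma(x,y)$ between $z$ and $z'$}.
\end{gathered}
\end{equation}

\subsection{The code}
The \emph{shape} of a sequence of slices is its $G$-orbit. When $G$ is torsion-free, it is determined by the shapes of consecutive pairs. In general we must record a little more.

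A choice of points $z_l\in v_l$ gives a word $(z_0^{-1}v_0,\,z_0^{-1}z_1,\,z_1^{-1}v_1,\dots)$ in a fixed finite ordered set of symbols. The lexicographically least such word is a complete invariant of the shape, and we use it to order shapes.

For $i\leq j-2$, let $G_{i,j}$ be the group of elements preserving each of $v_{i+1},\dots,v_{j-1}$. It acts freely on $v_{j-1}$, so its order is bounded. Let $n_{i,j}$ be the number of shapes of sequences
$$(v_i,\dots,v_{j-1},kv_j),\qquad k\in G_{i,j},$$
that are smaller than the shape of $(v_i,\dots,v_j)$. Note that $n_{i,j}=0$ if $G_{i,j}$ preserves $v_i$ or $v_j$. Put
$$c_j^+=\{(\#G_{i,j},\,n_{i,j})\colon i\leq j-2,\ n_{i,j}\neq0\},$$
and let $c_j^-$ be the corresponding set for the step from $v_j$ to $v_{j-1}$ in the reversed sequence. The \emph{code} of the sequence is the word whose $j$-th letter is
$$(\text{shape of }(v_{j-1},v_j),\ c_j^+,\ c_j^-).$$
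Only finitely many letters occur. Their involution reverses the pair and exchanges $c_j^\pm$, so that reversing a sequence applies the involution to its code.

\begin{lemma}\label{code}
\begin{itemize}
\item[i)] The letters number $i+1,\dots,j$ of the code determine the shape of $(v_i,\dots,v_j)$.
\item[ii)] This subword differs from the code of $(v_i,\dots,v_j)$ in boundedly many letters.
\end{itemize}
\end{lemma}
\begin{proof}
For i) we use induction on $j-i$, the case $j-i=1$ being clear. Suppose two sequences $v,v'$ give the same letters in this range. By induction, after a translation we have $v'_l=v_l$ for $i\leq l<j$, and $v'_j=kv_j$ with $k\in G_{i,j}$. If $G_{i,j}$ preserves $v_i$, we are done. If not, then $G_{i',j}$ is smaller than $G_{i,j}$ for $i'<i$. For $i'>i$, either it is larger, or it preserves $v_{i'}$ and $n_{i',j}=0$. So $n_{i,j}$ can be read from $c_j^+$, and it is the same for both sequences. Their shapes have the same rank in the same finite ordered set, hence are equal.

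For ii), indices below $i$ can contribute to $c_l^+$ only if the common stabilizer of $v_i,\dots,v_{l-1}$ does not preserve $v_l$. These stabilizers decrease with $l$ and have bounded order, so this happens boundedly many times. The same applies to $c_l^-$.
\end{proof}

If $G$ has type I, let $\Phi(g)$ be the code of $\gamma(1,g)$. It has no fixed letter and is reduced. Indeed, otherwise Lemma \ref{code} i) would give an element exchanging two distinct slices, and such an element has finite even order. If $G$ has type II, let $\Phi(g)$ be the code with a new fixed letter inserted between any two consecutive letters, so that it is again reduced.

In both cases $\Phi(g^{-1})=\ov{\Phi(g)}$. By \eqref{subpath} and Lemma \ref{code} ii), under the hypothesis of \eqref{subpath} we have
\begin{equation}\label{subcode}
\Phi(z^{-1}z')\approx\text{the subword of $\Phi(x^{-1}y)$ read between $z$ and $z'$}.
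\end{equation}

\begin{lemma}\label{regular}
The set $\Phi(G)$ is regular.
\end{lemma}
\begin{proof}
We use two classical theorems. The geodesic words of $G$ form a regular set \cite{Cannon}. A set of words is regular if and only if it is definable in monadic second-order logic, that is, with quantifiers over positions and sets of positions (B\"uchi, Elgot, Trakhtenbrot; see \cite{Thomas}).

Consider a geodesic word with vertices $1=g_0,\dots,g_n=g$, and let $T$ be their neighborhood of some large fixed radius. Represent points of $T$ as $g_ih$ with $h$ bounded. For fixed $u$, the equality $g_{i'}h'=g_ihu$ forces $|i-i'|$ to be bounded, and it can then be read from the letters between $i$ and $i'$. So we may quantify over points and subsets of $T$, use any $G$-invariant relation among points at bounded distance, and take transitive closures. The existence of a geodesic in $T$ through given points in a given order is definable too, being a reachability statement in the product of $T$ with the automaton for geodesic words.

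Active markers lie within $3\del$ of $[1,g]$. By Lemma \ref{screen} i), the points of their chains lie in $T$. So do the geodesics in the definitions of chains and of $Q(p,q)$, once each is stopped after the last point that it has to pass. The existence of a chain is then expressed by a transitive closure. Being axial is also definable, and hence so is $C(1,g)$.

The relation $\prec$ is read from positions, and for nearby points $\eta(z)-\eta(z')$ is a bounded count. So the slices and their order are definable. A choice of points $z_l\in v_l$ is a subset of $T$, and the lexicographic comparison of two choices is definable. The number $\#G_{i,j}$ counts the choices in $(v_{i+1},\dots,v_{j-1})$ giving the least word. The sets $kv_j$ are those sets near $v_{j-1}$ that can replace $v_j$ without changing the least word of $(v_{i+1},\dots,v_j)$. Thus the bounded numbers $\#G_{i,j}$ and $n_{i,j}$, and with them the letters of the code, are definable.

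Attach the $j$-th letter to the last position $i$ with $g_i$ within $\theta$ of $v_0\cup\dots\cup v_j$. This assignment is monotone and bounded-to-one. The geodesic words annotated in this way form a regular set, and the set of codes is a homomorphic image of it. Inserting the extra letter in type II preserves regularity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coding}]
Let $\hat L$ be the language of all subwords of words in $\Phi(G)$. Let $L\subset\hat L$ consist of the words $u$ for which the number of occurrences of $u$ in $\Phi(g)$ is unbounded as $g$ varies.

\smallskip
Claim 1: $V(G)\cong V(\hat L)$.

For $u\in\hat L$ choose an occurrence in some $\Phi(g)$, and points $z,z'$ in the first and last slices of that occurrence. Put $\Psi(u)=z^{-1}z'$. By Lemma \ref{code} i), other choices change $\Psi(u)$ only by bounded factors on the two sides. We may therefore compute $\Psi(u),\Psi(v),\Psi(uv)$ from one occurrence of $uv$. As the slices follow a geodesic, $f\circ\Psi$ is a potential on $\hat L$ whenever $f$ is a potential on $G$. By \eqref{subcode} and \eqref{edit}, $\Phi$ also pulls back potentials to potentials. Both pullbacks respect the cones and involutions. They are mutually inverse, because $\Phi\Psi(u)\approx u$ and $\Psi\Phi(g)$ equals $g$ up to bounded factors.

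\smallskip
Claim 2: $L$ is admissible and $V(\hat L)\cong V(L)$.

Take an automaton for $\Phi(G)$ in which every state lies on an accepted path. A path changes strongly connected component only boundedly many times. It follows that $L$ is the set of labels of paths inside components. So $L$ is regular and Lemma \ref{stable} ii) applies. The map $\Phi$ is bounded-to-one and increases length at most linearly. Hence $\hat L$ grows exponentially, and so does $L$.

Given $u,v\in L$, choose long $g,g'$ whose codes contain very many copies of $u$ and of $v$ respectively. Join $g,g',g,g',\dots$ as in (H3). The error in \eqref{subcode} does not depend on $g,g'$ or on the number of factors, so the code of the product contains $u,v,u,v,\dots$ disjointly and in this order, as many times as we wish. Some subword $upv$ is then read inside one component, which proves irreducibility.

\smallskip
Claim 3: if $G$ has type II, then so does $L$.

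Let $u\in L$ and take $g$ as above. As $\Rad(G)$ is trivial, an involution has infinitely many conjugates, so there is a long involution $\tau$. Let $s$ join $\tau$ to $g$, let $s'$ join $g$ to $\tau$, and put
$$h=\tau\, s\,g\,s'\,\tau\, s'^{-1}g^{-1}s^{-1}.$$
The powers of $h$ are products as in (H3). So $h$ has infinite order and $\Phi(h^n)$ contains at least $n$ copies of $u$. From now on bounds may depend on $h$, but not on $n$. Since $\tau h\tau=h^{-1}$, we have $\Phi(h^n)\approx\ov{\Phi(h^n)}$.

By \eqref{subpath}, $\gamma(1,h^n)\approx\gamma(h,h^n)\approx h\gamma(1,h^n)$. So the slices of $\gamma(1,h^n)$ satisfy $hv_j=v_{j+k}$ on an interval of indices whose length tends to infinity with $n$, where $k$ is bounded and non-zero. By Lemma \ref{code} ii), the words $\Phi(h^n)$ contain arbitrarily long subwords of bounded period. Hence there is a periodic bi-infinite word $\omega$ all of whose subwords occur in words $\Phi(h^n)$. These subwords belong to $L$.

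For any $n_0$, \eqref{subcode} shows that every long enough subword of any $\Phi(h^n)$ contains a word $\approx\Phi(h^{n_0})$, with an error independent of $n_0$. So $\omega$ contains such a word for every $n_0$. Therefore $\omega$ contains $u$, as well as arbitrarily long subwords of $\bar\omega$. By periodicity $\bar\omega$ is a shift of $\omega$. Thus $\omega$ has a center of symmetry, and a long subword with this center is a palindrome containing $u$.
\end{proof}

\section{$V(L)$ depends only on the type of $L$}\label{seclang}
In this section we finish the proof of Theorem \ref{main}. Let $t$ and $t^{-1}=\bar t$ be two new letters. For a language $S$, let $S*t$ be the language of reduced words
$$s_0t^{\ep_1}s_1\cdots t^{\ep_n}s_n,\qquad n\geq0,\quad s_i\in S,\quad \ep_i=\pm1,$$
where the \emph{syllables} $s_i$ may be empty. We first bring an admissible language to this form, and then we remove the constraints on the syllables.

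\begin{prop}\label{freeletter}
Let $L$ be admissible of type I or II. There is a regular language $S_0\subset L$ such that $V(L)\cong V((S_0\cup B)*t)$ for every alphabet $B$ containing that of $L$, provided that in type I the alphabet $B$ has no fixed letter.
\end{prop}
\begin{proof}
Step 1: the choice of a word $m$.

Let $\lambda>1$ be the growth rate of $L$. Closing up the words of length $n$ gives $\lambda^{n+o(n)}$ synchronizing words $\alpha$ of length $n+O(1)$, with all powers in $L$. If $\bar\alpha$ is a cyclic permutation of $\alpha$, then $\alpha$ is a product of two palindromes, and there are at most $\lambda^{n/2+o(n)}$ such words. So we can fix $\alpha$ for which the bi-infinite word $\alpha^\infty$ is not a shift of its reverse.

We take $m=\alpha^k$ with $k$ large, and write $m^{-1}=\bar m\neq m$. A \emph{return word} from $\ep$ to $\ep'$ is a word of $L$ with exactly two occurrences of $m^{\pm1}$, namely a prefix $m^\ep$ and a suffix $m^{\ep'}$. We arrange that there are at least four return words from $+$ to $+$. By irreducibility and exponential growth, we can choose successively four bi-infinite words $\cdots\alpha\alpha w_i\alpha\alpha\cdots$ with all subwords in $L$, each containing a subword that occurs neither in $\alpha^\infty$ nor in the previous ones. For large $k$ they do not contain $\bar m$, and each occurrence of $m$ lies in one of their two maximal periodic rays. The last occurrence in the left ray and the first in the right ray bound a return word, which determines the bi-infinite word. This gives four distinct return words.

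Let $S_0$ consist of the words of $L$ not containing $m^{\pm1}$, and put $S=S_0\cup B$.

\smallskip
Step 2: passing to a sublanguage of $S*t$.

Consider the graph with vertices $\pm$ that has an edge $y=(\ep,s,\ep')$ from $\ep$ to $\ep'$ for each reduced word $t^\ep st^{\ep'}$ with $s\in S$. Put $\bar y=(-\ep',\bar s,-\ep)$. A word of $S*t$ involving $t^{\pm1}$ amounts to a triple $(s_0,\pi,s_n)$, where $\pi$ is a path, possibly a single vertex.

Deleting the first and last letters of a return word from $\ep$ to $\ep'$ leaves a word $s\in S_0$. Let $X$ be the set of edges $(\ep,s,\ep')$ obtained in this way. Since $m^{\pm1}$ are synchronizing, gluing return words along $m^{\pm1}$ is a bijection $\pi\mapsto w_\pi$ from paths in $X$ to words of $L$ that begin and end with $m^{\pm1}$. Let $L_X\subset S*t$ be the language of words all of whose edges are in $X$.

Send $w\in L$ to $s_0t^{\ep_1}\cdots t^{\ep_n}s_n\in L_X$, where $m^{\ep_1},\dots,m^{\ep_n}$ are the occurrences of $m^{\pm1}$ in $w$ and the $s_i$ are the maximal subwords containing none. In the other direction, send $(s_0,\pi,s_n)$ to the three words $s_0,w_\pi,s_n$ of $L\cup B$, and leave words without $t^{\pm1}$ unchanged. These maps commute with the involution. Up to $\approx$, they commute with cutting and are inverse to each other, the first being applied to each of the three words separately. By \eqref{edit} they induce $V(L)\cong V(L_X)$.

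\smallskip
Step 3: absorbing the other edges.

Name four distinct loops at $+$ in $X$ as $o_+,c_+,\bar o_-,\bar c_-$, so that $o_\ep,c_\ep$ are loops at $\ep$. Call these four loops and their reverses \emph{special}.

For each edge $y=(\ep,s,\ep')\notin X$ we choose a word $w_y\in L$ beginning with $m^\ep$ and ending with $m^{\ep'}$, so that $w_{\bar y}=\ov{w_y}$. Below, $p$ and $p'$ are connecting words of bounded length.
\begin{itemize}
\item If $y\neq\bar y$, take $w_y=m^\ep psp'm^{\ep'}$ for one edge of the pair, omitting $s$ if it is a letter outside $L$.
\item If $y=\bar y$, then $s=ue\bar u$ with $e$ a fixed letter, so $L$ has type II. Fix once and for all a palindrome $z\in L$ containing $m$, and choose $w=m^\ep pup'$ with $wz\in L$. As $z$ is synchronizing, we may take $w_y=wz\bar w$.
\end{itemize}
Let $\iota(y)$ be the path corresponding to $w_y$, with all special loops deleted. Since $s$ contains no $m^{\pm1}$, the path has bounded length even before this deletion. So $\iota(y)\approx y$ as words, and the fibers of $\iota$ have size at most some $N_0$. Choose $\nu(y)\in\{0,\dots,N_0-1\}$ injectively on each fiber. For $n\geq0$ define a path in $X$ from $\ep$ to $\ep'$ by
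$$P_n(y)=o_\ep\,(c_\ep)^{nN_0+\nu(y)}\;\iota(y)\;(\ov{c_{-\ep'}})^{nN_0+\nu(\bar y)}\,\ov{o_{-\ep'}}.$$
This path determines $n$ and $y$, and $\ov{P_n(y)}=P_n(\bar y)$. It begins with one of $o_\pm$, ends with one of $\bar o_\pm$, and uses none of these four edges in between. So distinct occurrences of such paths never share an edge.

Define $S*t\to L_X$ by simultaneously replacing each edge $y\notin X$ by $P_0(y)$, and each occurrence of a path $P_n(y)$ by $P_{n+1}(y)$. As occurrences cannot overlap, no others are created, either by this operation or by the reverse replacements. So the map is a bijection, and it commutes with the involution. Cutting a word affects at most one replacement, and $y\approx P_0(y)$ and $P_n(y)\approx P_{n+1}(y)$ uniformly. Hence the map and its inverse are stable, and Lemma \ref{stable} i) concludes the proof.
\end{proof}

Let $E$ be the alphabet of six new letters $e_0,e_1,e_2,\bar e_0,\bar e_1,\bar e_2$.

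\begin{prop}\label{constraints}
If $S$ is a regular language with $A\subset S\subset\Red(A)$, then
$$V((S\cup E)*t)\cong V((\Red(A)\cup E)*t).$$
\end{prop}
\begin{proof}
We construct a stable bijection with stable inverse. It keeps the letters from $A$ and changes only what lies between them. We use the Schr\"oder--Bernstein construction, which turns two opposite injections into a bijection acting on each element by one injection or by the inverse of the other. The construction is canonical, so it respects any symmetry of the injections.

\smallskip
Step 1: obstructions and gates.

The \emph{skeleton} of a word of $(\Red(A)\cup E)*t$ is the sequence of its letters from $A$. Between consecutive letters of the skeleton there is a \emph{gap}. The content of a gap is either empty or belongs to the set $\Gamma$ of words that begin and end with $t^{\pm1}$ and have no letter from $A$. What precedes or follows the skeleton will never be changed.

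An \emph{obstruction} is an interval of the skeleton spelling a reduced word that is not in $S$, but whose proper subwords are. It has at least two letters, and it \emph{contains} the gaps between them. A word lies in $(S\cup E)*t$ exactly when every obstruction contains a non-empty gap.

No obstruction contains another. Suppose that several contain a common gap, which splits them as $u_iv_i$, with $u_{i+1}$ a proper suffix of $u_i$. Then $\Fol(u_i)\subset\Fol(u_{i+1})$, and $v_i$ shows that the inclusion is strict. So a gap lies in at most $N$ obstructions, where $N$ is the number of follower sets of $S$.

A \emph{gate} is a gap that is the first or last one of some obstruction. An obstruction sharing a gap with an obstruction $I$ contains the first or last gap of $I$. So $I$ contains at most $4N$ gates. We call $I$ \emph{live} if all its gaps other than gates are empty.

Fix everything in the word except the contents of the gates. Let $\Omega_3$ be the set of all fillings of the gates by elements of $\Gamma\cup\{\emptyset\}$. Let $\Omega_0$ be the set of those in which each live obstruction has a non-empty gate. We need a bijection $\Omega_0\to\Omega_3$.

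\smallskip
Step 2: storing information in the gates.

Let $\bbB$ be the set of finite binary strings. Embed $\bbB\times\Gamma\times\bbB$ in $\Gamma$ by
$$(i_1\cdots i_k,\ w,\ j_1\cdots j_l)\mapsto (te_{i_1})\cdots(te_{i_k})\;te_2\,w\,e_2t\;(e_{j_l}t)\cdots(e_{j_1}t).$$
In turn, $\Gamma\cup\{\emptyset\}$ injects into $\bbB\times\Gamma\times\bbB$ by $w\mapsto(\emptyset,w,\emptyset)$ and $\emptyset\mapsto(0,t,\emptyset)$. We obtain bijections
\begin{equation}\label{stacks}
\Gamma\ \longleftrightarrow\ \bbB\times\Gamma\times\bbB\ \longleftrightarrow\ \Gamma\cup\{\emptyset\}
\end{equation}
that change boundedly many letters. We call the two binary strings the left and right \emph{stacks}.

The two skeleton letters around a gate form a reduced word, which differs from its image under the involution. Declare one word in each such pair to be positive. At a positive gate we use \eqref{stacks} as it stands. At a negative gate we conjugate it by the involution and exchange left and right. With this convention \eqref{stacks} commutes with reversing the whole word.

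For $0\leq k\leq N$ let $\Lambda_k=\{-1,0,1\}^k$, and let $\bar\xi$ be $\xi\in\Lambda_k$ reversed and negated. Choose an injection $\beta:\Lambda_k\to\{0,1\}^{2k}$. The injections $(u,v)\mapsto(u,0,v)$ and $(u,\xi,v)\mapsto(\beta(\xi)u,\beta(\bar\xi)v)$ give a bijection
$$\Theta_k:\bbB\times\Lambda_k\times\bbB\to\bbB\times\bbB.$$
It changes boundedly many digits, and it carries $(u,\xi,v)\mapsto(v,\bar\xi,u)$ to the exchange of the two factors. Note that $\Theta_0$ is the identity.

\smallskip
Step 3: the bijection.

The gates cut each live obstruction into pieces. A \emph{labeling} assigns, separately for each live obstruction, a value in $\{-1,0,1\}$ to each of its pieces, with $-1$ on the first and $1$ on the last. A gate is \emph{forced} if some live obstruction has different values on its two sides. Let $\Omega_2$ be the set of all pairs of a filling and a labeling, and let $\Omega_1$ be the set of pairs in which all forced gates are non-empty. We give three bijections.

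\begin{itemize}
\item $\Omega_1\to\Omega_0$. Each live obstruction has a forced gate, so the filling of a pair in $\Omega_1$ lies in $\Omega_0$. Given a filling in $\Omega_0$, a compatible labeling amounts to an element of $\Lambda_k$ for each two successive non-empty gates, where $k$ is the number of live obstructions containing both, listed from left to right. Use $\Theta_k$ to absorb this element into the right stack of the first gate and the left stack of the second. Here the stacks come from the left half of \eqref{stacks}, so the set of non-empty gates is unchanged and the operation is invertible.

\item $\Omega_1\to\Omega_2$. Keep the labeling, and apply the bijection $\Gamma\to\Gamma\cup\{\emptyset\}$ at the forced gates.

\item $\Omega_2\to\Omega_3$. An arbitrary labeling amounts to an element of $\Lambda_k$ for each two successive gates, with $k$ as before. Absorb it by $\Theta_k$, now using the right half of \eqref{stacks}.
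\end{itemize}
Composing, we get a bijection $(S\cup E)*t\to(\Red(A)\cup E)*t$. It commutes with the involution, which acts on labelings by reversing and negating.

\smallskip
Step 4: stability.

The content of each gate changes by boundedly many letters. Join each gate to the obstructions containing it, obtaining a graph of bounded valence. Each of the three bijections, and each inverse, computes the new data at a vertex from the data within bounded distance in this graph. The data are the contents, the labels, the signs of the gates, liveness, and the left-to-right order.

Cutting a word destroys at most $N$ obstructions and creates none. So at most $2N$ gaps stop being gates, and at most $2N^2$ obstructions are affected by this. Outside a bounded neighborhood of these vertices, the outputs for the whole word and for its two parts agree. Hence the bijection and its inverse are stable, and Lemma \ref{stable} i) applies.
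\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G$ and $G'$ have the same type, and let $L,L'$ be given by Proposition \ref{coding}. Let $A$ be the disjoint union of their alphabets. Apply Proposition \ref{freeletter} with $B=A\cup E$, and then Proposition \ref{constraints} with $S=S_0\cup A$. This gives
$$V(G)\cong V(L)\cong V((S_0\cup A\cup E)*t)\cong V((\Red(A)\cup E)*t).$$
The same holds for $G'$, with the same last term. By Lemma \ref{cone}, $\scrD(G)$ and $\scrD(G')$ are isometric. Finally, $F_2$ has type I and $\Z/2*\Z/2*\Z/2$ has type II.
\end{proof}

\section{The topology and the completion of $\scrD(G)$}\label{sectop}
We end with the proof of Theorem \ref{topology}. For a compact convex set $K$, let $\Aff(K)$ be the space of continuous affine functions with the supremum norm. Let $\bbP(K)$ be the set of rays of strictly positive elements, with Hilbert's metric $\log(\max(\phi/\psi)\max(\psi/\phi))$. This metric is complete, and on the representatives with $\phi(\mu_0)=1$, for a fixed $\mu_0\in K$, it induces the norm topology.

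We use the following results.
\begin{itemize}
\item Up to affine homeomorphism there is only one metrizable Choquet simplex with more than one point whose extreme points are dense, the \emph{Poulsen simplex}. Every metrizable Choquet simplex is affinely homeomorphic to one of its closed faces \cite{LOS}.
\item A closed face of a metrizable Choquet simplex is the image of a continuous affine retraction \cite{Lazar}.
\item A $\sigma$-compact normed space containing an infinite-dimensional compact convex set is homeomorphic to $\Sigma$ \cite{CDM}.
\end{itemize}

Let $L$ be given by Proposition \ref{coding}. The shift and the involution generate an action of the infinite dihedral group on the compact space of bi-infinite words with all subwords in $L$. Its invariant probability measures form a metrizable Choquet simplex $K$.

\begin{lemma}\label{poulsen}
$K$ is the Poulsen simplex. The symmetric part of $V(L)$ is isomorphic, as an ordered vector space, to a dense subspace $W\subset\Aff(K)$ that contains the constants and is spanned by a compact convex symmetric set.
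\end{lemma}
\begin{proof}
Measures on periodic orbits are dense among shift-invariant measures, by the usual argument \cite{Sigmund}: approximate by a finite convex combination of ergodic measures, join long generic words by bounded connecting words, and close up. Averaging a periodic measure with its reverse gives the uniform measure on one dihedral orbit, which is extreme in $K$. So the extreme points are dense, and there are infinitely many of them.

For a symmetric potential $F$ of defect $C$ and $\mu\in K$, put
$$\hat F(\mu)=\lim_{n\to\infty}\frac1n\int F(\omega_1\cdots\omega_n)\,d\mu(\omega).$$
By almost additivity the $n$-th term is within $C/n$ of the limit, so $\hat F\in\Aff(K)$. If $F$ is bounded below, then $\hat F\geq0$. Conversely, suppose $\hat F\geq0$, and close up $w\in L$ to $\alpha$. Then $F(w)$ is within bounded distance of $\lim F(\alpha^n)/n\geq0$, so $F$ is bounded below. Thus $F\mapsto\hat F$ is an order isomorphism onto its image $W$.

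Word length maps to the constant $1$, and the functions counting occurrences of $w$ and $\bar w$ separate the points of $K$. So $W$ is dense. Finally, the symmetric potentials with defect at most $1$ and with $|F|\leq1$ on letters form a convex symmetric set, compact for pointwise convergence. By the estimate above, $F\mapsto\hat F$ is continuous on this set, and the image spans $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{topology}]
By Lemmas \ref{cone} and \ref{poulsen}, $\scrD(G)$ is isometric to the dense subset of $\bbP(K)$ represented by elements of $W$.

For i), let $W_0=\{\phi\in W\colon\phi(\mu_0)=0\}$. Then $\scrD(G)$ is homeomorphic to $\{\phi\in W_0\colon 1+\phi>0\}$, and $\phi\mapsto\phi/(1+\min\phi)$ maps this set homeomorphically onto $W_0$. The normed space $W_0$ is infinite-dimensional, and it is the union of the integer multiples of a compact convex set. So it is homeomorphic to $\Sigma$.

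For ii), we have seen that the completion is $\bbP(K)$. Let $\phi\in\Aff(K)$ be strictly positive. The set $\{\mu/\phi(\mu)\colon\mu\in K\}$ is another compact base of the cone of invariant measures. So it is a metrizable Choquet simplex, and its extreme points are again dense. An affine homeomorphism from $K$ onto it extends to an automorphism of the cone, which induces an isometry of $\bbP(K)$ sending $[\phi]$ to $[1]$. Hence the isometry group is transitive.

Finally, let $Y$ be the disjoint union of two copies of $[0,1]$. Retracting $K$ onto a face isomorphic to the simplex of probability measures on $Y$ gives an order embedding $C(Y)\to\Aff(K)$ that preserves constants. Composing it with $f\mapsto(e^{f/2},e^{-f/2})$ embeds $C([0,1])$ isometrically in $\bbP(K)$. By the Banach--Mazur theorem, $C([0,1])$ contains every separable metric space.
\end{proof}

\end{document}
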